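\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Dynamically stable solutions of semilinear elliptic equations\\ are planar in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bounded solutions of $-\Delta u=f(u)$ which are stable, in the sense of Lyapunov and in the uniform norm, as steady states of the associated heat flow. By the theorem of Casten, Holland and Matano, they are constant in a bounded convex domain with Neumann conditions. We prove that in $\R^n$ they are planar and monotone, for every $n$ and every $f\in C^1$. With linear stability in place of dynamical stability, this is the stable form of De Giorgi's conjecture, which fails for $n\ge8$. The proof rests on a separation theorem: if a solution lies above all small translates of another one, then a monotone planar solution lies between them.

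The method also gives a Liouville theorem for the linearized equation with no growth assumption. Finally, we show that no convex domain, bounded or not, carries an asymptotically stable pattern.
\end{abstract}

\paragraph{Keywords:} Semilinear elliptic equations; Lyapunov stability; Planar symmetry; De Giorgi's conjecture; Liouville property; Convex domains.

\medskip
\noindent\textbf{AMS Class. No:} 35B35, 35B06, 35B53, 35J61, 35K57.

\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}
Let $\Omega$ be $\R^n$ or a smooth domain of $\R^n$, and let $f\in C^1(\R)$. Throughout, a \emph{solution} is a function $u$ such that
\begin{equation}\label{eq}
\left\{\begin{aligned}
&-\Delta u=f(u)&&\text{in }\Omega,\\
&\D_\nu u=0&&\text{on }\D\Omega,\\
&u\in C^2(\Omega)\cap C^1(\overline\Omega),\qquad u,\nabla u\in L^\infty(\Omega).
\end{aligned}\right.
\end{equation}
Solutions are steady states of the evolution problem
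\begin{equation}\label{flow}
\D_tv-\Delta v=f(v)\ \text{ in }\Omega,\qquad \D_\nu v=0\ \text{ on }\D\Omega,\qquad v(0,\cdot)=v_0,
\end{equation}
whose solutions are understood to be classical and bounded on bounded time intervals.

\begin{definition}
A solution $u$ is \emph{dynamically stable} if for every $\eps>0$ there is $\delta>0$ such that, for continuous $v_0$ with $\|v_0-u\|_\infty\le\delta$, the solution of \eqref{flow} is global and $\|v(t)-u\|_\infty\le\eps$ for all $t>0$. It is \emph{asymptotically stable} if moreover $\|v(t)-u\|_\infty\to0$ when $\delta$ is small.
\end{definition}

Dynamical stability implies \emph{linear stability} \cite[Appendix B]{No}, that is,
\[
\lambda_1(u):=\inf\Big\{\int_\Omega|\nabla\zeta|^2-f'(u)\zeta^2\ :\ \zeta\in C^1_c(\overline\Omega),\ \|\zeta\|_{L^2}=1\Big\}\ge0 .
\]
A non-constant solution with one of these stability properties is called a \emph{pattern}. We say that $u$ is \emph{planar} if $u(x)=\bar u(e\cdot x)$ for a unit vector $e$, and \emph{monotone planar} if $\bar u$ can be taken nondecreasing. Constants are included.

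\begin{theorem}[\cite{CH,Ma}]
In a bounded convex domain, every linearly stable solution is constant. In particular, so is every dynamically stable solution.
\end{theorem}

Nordmann \cite{No} asked what remains of this theorem in unbounded convex domains. He proved that $u$ is constant if $\lambda_1(u)>0$, and that $u$ is planar if $\lambda_1(u)\ge0$ and $|\Omega\cap B_R|=O(R^2)$. Some restriction is needed in the second result, since $\R^8$ carries non-planar solutions with $\lambda_1\ge0$.

The theorem of Casten, Holland and Matano was designed to decide which steady states persist under perturbation. We return to this dynamical question, and show that in the whole space its answer depends neither on the dimension nor on the nonlinearity.

\subsection{Context, general remarks, and references}
For the Allen--Cahn nonlinearity $f(u)=u-u^3$, the stable form of De Giorgi's conjecture asserts that linearly stable solutions in $\R^n$ are planar when $n\le7$. The case $n=2$ is classical \cite{GG,AC}. The case $n=3$ was settled in \cite{CFFFS,LLWWWW}, and a proof for $n\le7$ is given in the preprint \cite{OA}. For $n\ge8$ there are non-planar linearly stable solutions \cite{PW}, and even minimizers \cite{LWW}. For $n\ge9$ there are monotone ones \cite{DKW}. Dancer \cite{Da} conjectured a classification in low dimensions for general $f$. The proofs for $n\ge3$ just quoted, like Savin's theorem \cite{Sa}, use the double-well structure to describe the level sets.

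The argument which works for every $f$ is the Liouville property of Berestycki, Caffarelli and Nirenberg \cite{BCN}. If $\varphi>0$ solves the linearized equation, then
\begin{equation}\label{quot}
\dv\big(\varphi^2\nabla(\D_iu/\varphi)\big)=0,
\end{equation}
and under a quadratic growth condition $\D_iu/\varphi$ is constant. Barlow \cite{Ba} showed that for $n\ge3$ an equation $\dv(\varphi^2\nabla\sigma)=0$ can have non-constant bounded solutions, even with $\varphi$ bounded. Nordmann \cite[Section 3.2]{No} points out that little is known on what can be gained from the fact that the numerators in \eqref{quot} are derivatives of $u$. For double-well potentials, Barlow, Bass and Gui \cite{BBG} obtained planar symmetry in all dimensions when the level sets are uniformly Lipschitz graphs.

On the dynamical side, Ogiwara and Matano \cite{OM} proved that the orbit of a stable equilibrium under a connected symmetry group is totally ordered, under a strong order-preserving hypothesis. For translations of $\R^n$ this hypothesis is not available, because two ordered solutions can touch at infinity. The sliding proofs of Gibbons' conjecture \cite{BHM,Fa} control such contacts by assuming uniform limits and a sign for $f'$ near the limits. We borrow from these works the comparison of $u$ with its translates. Our contribution is an analysis of the contact at infinity which needs no information on $u$ or $f$.

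\subsection{Main results}
We begin with the classification of dynamically stable solutions.

\begin{theorem}\label{main}
Let $n\ge1$ and $f\in C^1(\R)$. Every dynamically stable solution in $\R^n$ is monotone planar.
\end{theorem}

Only the initial data $u+\delta$, $\delta>0$, are used in the proof. By even reflection, the theorem therefore holds in half-spaces and slabs as well. If the zeros of $f$ are simple, the barriers of Fife and McLeod \cite{FM} give the converse. The dynamically stable solutions are then exactly the zeros of $f$ at which $f'<0$ and the non-constant monotone planar solutions.

Theorem \ref{main} is deduced from a statement which involves no stability. It is reminiscent of the strong half-space theorem for minimal surfaces \cite{HM}. For $h>0$, set
\[
u_h(x):=\max_{|y|\le h}u(x+y).
\]

\begin{theorem}\label{sep}
Let $u$ and $U$ be solutions in $\R^n$ with $u_h\le U$ for some $h>0$. Then there is a monotone planar solution $P$ such that $u_h\le P\le U$. One can take for $P$ the limit, as $t\to+\infty$, of the solution of \eqref{flow} with initial datum $u_h$.
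\end{theorem}

In particular, the counterexamples of \cite{PW,LWW,DKW} are dynamically unstable, although some of them minimize the energy. With the half-space theorem of Lee \cite{Le}, one can say where the instability leads.

\begin{corollary}\label{ac}
Let $f(u)=u-u^3$ and let $u$ be a non-planar solution in $\R^n$. For every $\delta>0$, the solution of \eqref{flow} with initial datum $u+\delta$ converges to $1$ locally uniformly.
\end{corollary}

The next result is the linear counterpart of Theorem \ref{main}. It shows that Barlow's phenomenon does not occur for the gradient of a solution.

\begin{theorem}\label{lin}
Let $u$ be a solution in $\R^n$. If $-\Delta\varphi=f'(u)\varphi$ has a positive solution with $|\nabla u|\le C\varphi$ for some constant $C$, then $u$ is monotone planar.
\end{theorem}

Taking $\varphi=\D_nu$, we find that a solution which is monotone in an open cone of directions is planar. This extends the theorem of \cite{BBG} on Lipschitz level sets to every $f$. Theorems \ref{sep} and \ref{lin} become false if a drift term is added to the equation, since conical travelling fronts are monotone in such a cone \cite{HMR}.

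For general convex domains we prove the following, by a much more elementary argument.

\begin{theorem}\label{convex}
Let $\Omega$ be convex, possibly unbounded, and let $u$ be a solution. Suppose that for some $\delta>0$ the solution of \eqref{flow} with initial datum $u+\delta$ is global, bounded, and converges pointwise to $u$. Then $u$ is constant. In particular, there is no asymptotically stable pattern in $\Omega$.
\end{theorem}

Planar fronts in straight cylinders show that dynamical stability is not enough here. We stress that Dancer's conjecture, in which only $\lambda_1\ge0$ is assumed, is not settled by our results. We also leave the following open.

\begin{question}
Which unbounded convex domains carry dynamically stable patterns?
\end{question}

\subsection{Outline of the paper}
Section \ref{s:prel} describes the method and contains two elementary lemmas. Theorem \ref{convex} is proved in Section \ref{s:convex}. The core of the paper is Section \ref{s:liou}, where we show that a solution cannot be persistently flat in two different directions. Theorems \ref{main}, \ref{sep}, \ref{lin} and Corollary \ref{ac} are derived in Section \ref{s:planar}.

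\section{Preliminaries: comparison with translates}\label{s:prel}
Let $\Omega=\R^n$. The derivatives of a solution belong to $W^{2,q}_{loc}$ for all $q<\infty$ and solve the linearized equation. The difference of two solutions solves a linear equation with a bounded coefficient, so that Harnack's inequality and the strong maximum principle apply to ordered pairs. The proof of Theorem \ref{main} has four steps.

\medskip\noindent\textbf{Step 1.} Stability provides a solution $U$, uniformly close to $u$, with $u_h\le U$. The closed set $K=\{y:u(\cdot+y)\le U\}$ then contains a ball centered at $0$.

\medskip\noindent\textbf{Step 2.} We let a ball inside $K$ touch $\D K$ at $y_0$, with normal $e$. If $u(\cdot+y_0)$ and $U$ agree at one point, they coincide, and $\nabla u$ is parallel to $e$.

(In general the contact takes place at infinity, possibly where $\nabla u$ tends to zero.)

\medskip\noindent\textbf{Step 3.} On the set of near contact, $\nabla u$ is almost parallel to $e$. Moreover, the distance between the level sets of $u(\cdot+y_0)$ and $U$ solves an equation in divergence form.

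\medskip\noindent\textbf{Step 4.} This equation forces the set of near contact to contain long, almost straight curves. Two such sets with non-parallel normals would cross, which is impossible. Hence $K$ contains a slab, and the symmetry follows.

\medskip
The first step relies on the following lemma.

\begin{lemma}\label{minimal}
Let $u$ be a solution in $\R^n$ and $h>0$. Suppose that the solution $v$ of \eqref{flow} with initial datum $u_h$ is global and bounded. Then $v$ is nondecreasing in $t$ and converges locally uniformly to a solution $U_h\ge u_h$. Either $U_h$ is monotone planar, or $\lambda_1(U_h)\ge0$.
\end{lemma}

\begin{proof}
By comparison, $v(t)\ge u(\cdot+y)$ for $|y|\le h$, that is, $v(t)\ge v(0)$. Comparing again, $v$ is nondecreasing in $t$. The convergence follows from parabolic estimates.

Suppose that $U_h=u_h$, and choose $|y|\le h$ with $U_h(0)=u(y)$. The strong maximum principle gives $U_h=u(\cdot+y)$. Thus, for every $x$, the maximum of $u(x+\cdot)$ over $\overline B_h$ is attained at $y$. So $\nabla u$ is everywhere a nonnegative multiple of $y$, and $U_h$ is monotone planar.

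Otherwise $w=U_h-v$ is positive for $t>0$. If $\lambda_1(U_h)<0$, the operator $-\Delta-f'(U_h)$ has a negative Dirichlet principal eigenvalue $-2\kappa$ in some ball $B$, with eigenfunction $\phi>0$. For large $t$ we have $\D_tw\ge\Delta w+(f'(U_h)-\kappa)w$ in $B$. Hence $\frac{d}{dt}\int_Bw\phi\ge\kappa\int_Bw\phi>0$, which contradicts $\D_tw\le0$.
\end{proof}

The second lemma is classical.

\begin{lemma}\label{oned}
A planar solution in $\R^n$ with $\lambda_1\ge0$ is monotone planar.
\end{lemma}

\begin{proof}
Let $\bar u$ be the profile. Using product test functions which vary slowly in the transverse variables, we see that $Q(\zeta)=\int_\R\zeta'^2-f'(\bar u)\zeta^2$ is nonnegative. Let $\eta_R$ be a standard cut-off equal to $1$ on $[-R,R]$. Then $Q(|\bar u'|\eta_R)=\int\bar u'^2\eta_R'^2\to0$. By the Cauchy--Schwarz inequality for $Q$, the function $|\bar u'|$ solves the linearized equation. Being nonnegative, it is positive or identically zero.
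\end{proof}

\section{Patterns in unbounded convex domains -- proof of Theorem \ref{convex}}\label{s:convex}
Translations are not available in $\Omega$, so we use a maximum principle in two points, in the manner of \cite{AnC}. Let $v$ be the solution starting from $u+\delta$, and choose $h>0$ with $h\|\nabla u\|_\infty\le\delta$. We claim that
\begin{equation}\label{twopoint}
u(y)\le v(t,x)\qquad\text{for all }t\ge0\text{ and }x,y\in\overline\Omega\text{ with }|x-y|\le h .
\end{equation}
Letting $t\to+\infty$ then gives $u(y)\le u(x)$ whenever $|x-y|\le h$, so that $u$ is constant.

Let $k$ be a Lipschitz constant of $f$ on an interval containing the values of $u$ and $v$. Fix $x_0\in\Omega$ and $\tau,t_0>0$. For $0\le t\le t_0$ and $x,y$ as in \eqref{twopoint}, set
\[
\Theta=e^{-kt}\big(u(y)-v(t,x)\big)-\tau\big(|x-x_0|^2+|y-x_0|^2+5nt\big).
\]
It suffices to prove that $\Theta\le0$. If not, $\Theta$ has a positive maximum at some $(t,x,y)$. Since $\Omega$ is convex, $u(y)\le u(x)+\delta$, so $t>0$.

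Suppose that $x\in\D\Omega$. Convexity gives $(x-y)\cdot\nu\ge0$. For every $s>0$, a small displacement of $x$ in the direction $-\nu+s(y-x)$ therefore enters $\Omega$ and preserves $|x-y|\le h$. Letting $s\to0$, we obtain $\nu\cdot\nabla_x\Theta\ge0$. But $\nu\cdot\nabla_x\Theta=-2\tau(x-x_0)\cdot\nu<0$. Hence $x\in\Omega$, and in the same way $y\in\Omega$.

We may now move $x$ and $y$ by the same vector, which gives $e^{-kt}(\Delta u(y)-\Delta v(t,x))\le4n\tau$. Together with $\D_t\Theta\ge0$, this yields
\[
n\tau\le e^{-kt}\Big(f(u(y))-f(v(t,x))-k\big(u(y)-v(t,x)\big)\Big).
\]
The right-hand side is nonpositive, because $u(y)>v(t,x)$. This contradiction proves \eqref{twopoint}.\qed

\section{A Liouville type result, or the uniqueness of the limit normal}\label{s:liou}
In this section $u$ is a solution in $\R^n$. The next definition isolates the outcome of Step 3.

\begin{definition}\label{ln}
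A unit vector $e$ is a \emph{limit normal} of $u$ if, for every $\eps>0$, there are an open set $\G\subset\R^n$, a nonnegative function $d\in C^1(\G)$, and a continuous vector field $F$ on $\G$ with $\dv F=0$ in the sense of distributions, such that:
\begin{enumerate}
\item the set $O=\{x\in\G:d(x)<1\}$ is nonempty, and its closure in $\R^n$ is contained in $\G$;
\item in $\G$ we have $\psi:=\D_eu>0$, $\ |\nabla u-\psi e|\le\eps\psi$, and $\ |F-\psi^2\nabla d|\le\eps\psi^2|\nabla d|$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{unique}
Any two limit normals of $u$ are equal or opposite.
\end{proposition}

Adding dummy variables preserves limit normals, so we assume $n\ge4$. We attach a weight to $O$ and blow it down. The limit is carried by hyperplanes, on which its density is log-subharmonic and so cannot vanish on a set of codimension one. This produces the curves of Step 4.

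\subsection{The weight attached to a limit normal}
Let $e$ be a limit normal and $\eps\le1/4$. We write $x=(x',z)$ with $z=e\cdot x$. Primes refer to the variables $x'$, which are indexed by $a=1,\dots,n-1$. With $p=1/\eps$, define in $O$
\[
g=(1-d)^p,\qquad \omega=g\psi^2,\qquad Y=\frac{\nabla g}{g},\qquad J=-p(1-d)^{p-1}F,\qquad \sigma_a=\frac{\D_au}{\psi}.
\]
We extend $g$, $\omega$, $J$, and products such as $\omega|Y|^2$, by zero outside $O$. By the first condition in Definition \ref{ln}, $\sqrt g$, $\omega$ and $\sigma\omega$ belong to $C^1(\R^n)$, and $J$ is continuous. Note that $0\le g\le1$, and that $\sigma$ is $C^1$ in $\G$ with $|\sigma|\le\eps$.

Since $\dv J=p(p-1)(1-d)_+^{p-2}F\cdot\nabla d$, we have
\begin{equation}\label{J}
|J-\omega Y|\le\eps\,\omega|Y|,\qquad \big|\dv J-\omega|Y|^2\big|\le2\eps\,\omega|Y|^2 .
\end{equation}
The identity $\D_a\psi=\D_z(\sigma_a\psi)$ gives
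\begin{equation}\label{cons}
\D_a\omega-\D_z(\sigma_a\omega)=\omega Z_a,\qquad\text{where }Z_a:=Y_a-\sigma_aY_z+\D_z\sigma_a .
\end{equation}
This relation describes how the weight is transported along the level sets of $u$.

For $\eta\in C^1_c(\R^n)$, we claim that
\begin{equation}\label{cacc}
\int\omega|Y|^2\eta^2\le C\int\omega|\nabla\eta|^2,\qquad
\int\omega\big(|\nabla\sigma|^2+|Z-Y'|^2\big)\eta^2\le C\eps^2\int\omega|\nabla\eta|^2,
\end{equation}
with $C=C(n)$. The first inequality follows by testing $\dv J$ with $\eta^2$ and using \eqref{J}. For the second, the field $\psi^2\nabla\sigma_a=\psi\nabla\D_au-\D_au\nabla\psi$ is divergence free in $\G$, because $\psi$ and $\D_au$ solve the same linear equation. Testing with $g\sigma_a\eta^2$ gives
\[
\int\omega|\nabla\sigma|^2\eta^2\le C\eps^2\int\omega\big(|Y|^2\eta^2+|\nabla\eta|^2\big).
\]
We conclude with the first inequality and $|Z-Y'|\le\eps|Y|+|\nabla\sigma|$.

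\begin{lemma}\label{growth}
Let $M(R)=\int_{B_R}\omega$. If $\eps$ is smaller than a dimensional constant, there are $c_1,c_2>0$ such that $c_1R^{n-5/4}\le M(R)\le c_2R^n$ for all large $R$.
\end{lemma}

\begin{proof}
The upper bound holds because $\omega$ is bounded. For $\eta\in C_c^\infty(\R^n)$, \eqref{J} gives
\[
\frac12\int\omega|Y|^2\eta^2\le-\int J\cdot\nabla(\eta^2).
\]
By \eqref{J} and \eqref{cacc}, replacing $J$ with $\omega(Z,Y_z)$ changes the right-hand side by at most $C\eps\int\omega|\nabla\eta|^2$. We integrate the terms in $Z$ by parts with \eqref{cons}, and use $|Y_z\D_z(\eta^2)|\le\frac12|Y|^2\eta^2+2(\D_z\eta)^2$. This yields
\begin{equation}\label{test}
0\le\int\omega\Big[\Delta'(\eta^2)+2(\D_z\eta)^2+C\eps\big(|\nabla\eta|^2+|D^2(\eta^2)|\big)\Big].
\end{equation}
Set $\alpha=n-\frac{13}4>0$ and $\varrho=\big(1+|x'|^2+\frac{z^2}{4\alpha}\big)^{1/2}$. Then
\[
\Delta'\varrho^{-\alpha}=\alpha\varrho^{-\alpha-2}\Big((\alpha+2)\frac{|x'|^2}{\varrho^2}-(n-1)\Big)\le-\frac\alpha4\varrho^{-\alpha-2},
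\qquad 2(\D_z\varrho^{-\alpha/2})^2\le\frac\alpha8\varrho^{-\alpha-2}.
\]
Let $\eta$ be $\varrho^{-\alpha/2}$ times a standard cut-off, equal to $1$ in $B_R$ and supported in $B_{2R}$. For small $\eps$, the bracket in \eqref{test} is at most $-\frac\alpha{16}\varrho^{-\alpha-2}$ in $B_R$, and at most $CR^{-\alpha-2}$ elsewhere. Hence $M(2R)\ge cR^{\alpha+2}\int_{B_R}\omega\varrho^{-\alpha-2}$. Since $\omega\not\equiv0$ and $\alpha+2=n-\frac54$, the lemma follows.
\end{proof}

\subsection{Blow-down and vanishing of the normal flux}\label{s:blow}
Assume from now on, by contradiction, that $e_1$ and $e_2$ are limit normals with $e_1\ne\pm e_2$. Fix $L\ge4$ so large that the hyperplanes $\{e_1\cdot y=z_1\}$ and $\{e_2\cdot y=z_2\}$ meet in $B_{L/2}$ whenever $|z_1|,|z_2|\le1$. Constants $C$ may now depend on $n$ and $L$.

Let $\eps_k\to0$. For each $k$, consider the weights attached to $e_1$ and $e_2$ with $\eps=\eps_k$, and their masses $M_1$, $M_2$. The product $M_1M_2$ is $O(R^{2n})$ and each factor is nondecreasing. By Lemma \ref{growth}, we can therefore choose one radius $R=R_k$ such that, for $i=1,2$,
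\[
M_i(10LR)\le(10L)^{2n+1}M_i(R),\qquad R^{n-2}\|u\|_\infty^2\le\eps_k^2M_i(R).
\]
We treat the two normals separately, and drop the index $i$. Set $u_k(y)=R^{(n-2)/2}M(R)^{-1/2}u(Ry)$ and $g_k(y)=g(Ry)$. Let $\omega_k=g_k(\D_zu_k)^2$, and rescale $O$, $J$, $Y$, $\sigma$, $Z$ accordingly. Relations \eqref{J}--\eqref{cacc} are unchanged, and
\begin{equation}\label{bounds}
|u_k|\le\eps_k,\qquad\int_{B_1}\omega_k=1,\qquad
\int_{B_{5L}}\omega_k\Big(1+|Y_k|^2+\frac{|\nabla\sigma_k|^2+|Z_k-Y_k'|^2}{\eps_k^2}\Big)\le C .
\end{equation}
Let $D_r$ be the ball of radius $r$ centered at $0$ in $\R^{n-1}$, and $\mathcal C=D_L\times(-L,L)$.

The next lemma is where the boundedness of $u$ is used. As in homogenization theory, we correct the coordinate $z$, so that it becomes almost constant across each layer of $u$.

\begin{lemma}\label{flux}
The last component of $J_k$ tends to $0$ in the sense of distributions in $\mathcal C$.
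\end{lemma}

\begin{proof}
We omit the index $k$, so that $|u|\le\eps$. It suffices to construct $T\in C^1(\mathcal C)$ with
\begin{equation}\label{T}
|T-z|\le\eps^{3/4},\qquad\int_{\mathcal C}\omega|\nabla T|^2\le C\eps^{1/4}.
\end{equation}
Indeed, for $\phi\in C_c^1(\mathcal C)$ we then have, by \eqref{J} and \eqref{bounds},
\[
\int\phi J_z=\int\phi\,J\cdot\nabla T-\int(z-T)\big(\phi\dv J+J\cdot\nabla\phi\big)\longrightarrow0 .
\]

\noindent\textbf{Step 1. Definition of $T$.} Let $\chi_0(z)$ be a cut-off equal to $1$ on $[-2L,2L]$ and supported in $(-3L,3L)$. For $y'\in D_L$, set
\[
N(y')=\int\omega\chi_0^2\,dz,\qquad H(y')=\int_{-3L}^{3L}\omega\big(1+|Y|^2+|\nabla\sigma|^2\big)dz,\qquad\theta=\eps^{1/4}(1+N)^{1/2}.
\]
By \eqref{bounds}, $\int_{D_L}(N+H)\le C$. By \eqref{cons}, $|\nabla N|\le C(NH)^{1/2}$, so that
\begin{equation}\label{theta}
\frac{|\nabla\theta|^2}{\theta^2}\le\frac{CH}{1+N}.
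\end{equation}
Let
\[
q=\frac\omega{\theta^2},\qquad\mu=\sqrt{1+q},\qquad V=\frac{\sqrt g\,u}\theta ,
\]
and define $T=T(y',z)$ by
\begin{equation}\label{defT}
\int_T^z\mu(y',s)\,ds=V(y',z).
\end{equation}
Since $\mu\ge1$ and $|V|\le\eps^{3/4}$, the function $T$ is well defined, of class $C^1$, and $|T-z|\le\eps^{3/4}$. We only need to estimate $\nabla T$ in $O$, where
\[
\D_zV=\sqrt q+\tfrac12VY_z,\qquad\D_aV=\sigma_a\sqrt q+V\Big(\tfrac12Y_a-\frac{\D_a\theta}\theta\Big).
\]
Below, $\mu(T)$ stands for $\mu(y',T)$. Quantities without an argument are evaluated at $(y',z)$.

\medskip\noindent\textbf{Step 2. The normal derivative.} Differentiating \eqref{defT} gives
\[
\mu(T)\,\D_zT=\mu-\sqrt q-\tfrac12VY_z .
\]
Since $0<\mu-\sqrt q\le q^{-1/2}$, we get $\omega(\D_zT)^2\le2\theta^2+\eps^{3/2}\omega|Y|^2$. The integral of this over $\mathcal C$ is at most $C\eps^{1/2}$.

\medskip\noindent\textbf{Step 3. The other derivatives.} By \eqref{cons}, we have $(\D_a-\sigma_a\D_z)q=q\,(Z_a+\D_z\sigma_a-2\D_a\theta/\theta)$. Using $q/\mu\le\min(\sqrt q,\mu)$ and $\mu-1\le\sqrt q$, we deduce that
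\[
\D_a\mu=\D_z\big(\sigma_a(\mu-1)\big)+E_a,\qquad|E_a|\le C\sqrt q\,\big(|Y|+|\nabla\sigma|\big)+\mu\frac{|\nabla\theta|}\theta .
\]
Outside $O$, this holds with $\sigma_a(\mu-1)=E_a=0$. Differentiating \eqref{defT}, we find
\[
\mu(T)\,\D_aT=\sigma_a\big(\mu-1-\sqrt q\big)-\big[\sigma_a(\mu-1)\big](T)+\int_T^zE_a\,ds-V\Big(\tfrac12Y_a-\frac{\D_a\theta}\theta\Big).
\]
The first term is at most $\eps$ in absolute value, and the second at most $\eps\mu(T)$. We bound the integral by means of \eqref{defT} and the Cauchy--Schwarz inequality on an interval of length at most $\eps^{3/4}$. This gives
\[
|\D_aT|\le2\eps+C\eps^{3/4}\Big(|Y|+\frac{|\nabla\theta|}\theta\Big)+C\,\frac{\eps^{3/8}H^{1/2}}\theta .
\]
Now $\int_{-L}^L\omega\,dz\le N$ and $N/\theta^2\le\eps^{-1/2}$. With \eqref{bounds} and \eqref{theta}, we obtain
\[
\int_{\mathcal C}\omega|\nabla'T|^2\le C\eps^{3/2}+C\eps^{1/4}\int_{D_L}H\le C\eps^{1/4},
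\]
which completes the proof of \eqref{T}.
\end{proof}

\subsection{Positivity of the limit density}\label{s:dens}
Along a subsequence, $\omega_k$ and $\omega_k|Y_k|^2$ converge to Radon measures $\mathsf m$ and $\mathsf e$ on $\mathcal C$, with $\mathsf m(\overline B_1)\ge1$ and $\mathsf m(\mathcal C)\le C$. By \eqref{cons}, $\omega_kZ_k\to\nabla'\mathsf m$ in the sense of distributions. By \eqref{J} and \eqref{bounds}, $\omega_kY_k'$ and $J_k'$ have the same limit. Thus \eqref{J} and Lemma \ref{flux} give
\begin{equation}\label{lap}
\Delta'\mathsf m=\mathsf e .
\end{equation}
Passing to the limit in $\omega_k|Y_k+(b,0)|^2\ge0$, we deduce that
\begin{equation}\label{logsub}
\Delta'\mathsf m+2b\cdot\nabla'\mathsf m+|b|^2\mathsf m\ge0\qquad\text{for all }b\in\R^{n-1}.
\end{equation}
No derivative in $z$ appears in these relations, so they can be localized in height. For a smooth $\chi(z)\ge0$ supported in $(-2,2)$, let $S_\chi$ be the projection of $\chi\mathsf m$ on $D_L$. It satisfies \eqref{logsub}.

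\begin{lemma}\label{density}
There are such functions $\chi_j$, whose supports shrink to a point $z_*\in[-1,1]$, and numbers $c_j>0$, such that $c_jS_{\chi_j}$ converges weakly to a nonnegative subharmonic function $S_*$ on $D_L$. The set $\{S_*=0\}$ has zero $(n-2)$-dimensional Hausdorff measure.
\end{lemma}

\begin{proof}
Take a smooth partition of unity on $\R$ whose members are supported in intervals of length less than $1/j$, and keep those whose support meets $[-1,1]$. Summing over them, $\sum S_\chi(\overline D_1)\ge1$ and $\sum S_\chi(D_L)\le C$. So one of them, $\chi_j$, satisfies $S_{\chi_j}(\overline D_1)>S_{\chi_j}(D_L)/(2C)$. Let $c_j=1/S_{\chi_j}(D_L)$. Along a subsequence the supports shrink to a point, and $c_jS_{\chi_j}$ converges to a nonzero measure $S_*$ which satisfies \eqref{logsub}.

Taking $b=0$ shows that $S_*$ is a subharmonic function. If $S$ is a mollification of $S_*$ plus a positive constant, optimizing in $b$ gives $|\nabla S|^2\le S\Delta S$. This means that $\log S$ is subharmonic. Since radial mollifications decrease to $S_*$, the function $\log S_*$ is subharmonic, and it is not identically $-\infty$. Hence $\{S_*=0\}$ is polar in $\R^{n-1}$, and has Hausdorff dimension at most $n-3$; see \cite[Chapter 5]{AG}.
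\end{proof}

\subsection{Crossing of two families -- proof of Proposition \ref{unique}}
We apply Sections \ref{s:blow} and \ref{s:dens} to both normals, along a common subsequence, and regard $S_*^i$ as a function on the hyperplane $\{e_i\cdot y=z_*^i\}$. The two hyperplanes meet in $B_{L/2}$ along a set of positive $(n-2)$-dimensional measure. By Lemma \ref{density}, this set contains a point $y_*$ at which $S_*^1$ and $S_*^2$ are both positive.

Let $\Pi$ be the plane spanned by $e_1$ and $e_2$, and let $\xi_i\in\Pi$ be a unit vector orthogonal to $e_i$. On the $i$-th hyperplane we use the coordinates $y_*+t\xi_i+w$, where $t\in\R$ and $w\in\Pi^\perp\simeq\R^{n-2}$. Let $Q_r=(-r,r)^{n-1}$ in these coordinates. Fix $\gamma>0$, small in terms of $n$ and of the angle between $e_1$ and $e_2$.

\medskip\noindent\textbf{Step 1. A box in which the weight varies little.} Since $S_*$ is subharmonic and finite at $y_*$, Jensen's formula gives $r^{3-n}\Delta S_*(\overline Q_r)\to0$ as $r\to0$. By the mean value inequality, $\int_{Q_r}S_*\ge c\,r^{n-1}S_*(y_*)$. We may thus fix a small $r$ such that, for both normals,
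\[
r^2\Delta S_*(\overline Q_r)<\gamma^2\int_{Q_r}S_* .
\]
The same strict inequality holds for $S_\chi$, where $\chi=\chi_j$ and $j$ is large. We fix $j$ so that, in addition, $\chi$ is supported in $(z_*-\gamma r,z_*+\gamma r)$. Let $S_k(y')=\int\chi\omega_k\,dz$. By \eqref{lap}, for large $k$,
\begin{equation}\label{box}
r^2\int_{Q_r\times\R}\chi\omega_k|Y_k|^2\le\gamma^2\int_{Q_r}S_k ,
\end{equation}
and $\int_{Q_r}S_k$ stays bounded away from $0$. Set
\[
G_k(y')=\int\chi\omega_k|Z_k|\,dz+\eps_k(1+r)\|\chi'\|_\infty\int_{-L}^L\omega_k\big(1+|Z_k|\big)dz .
\]
By \eqref{cons}, \eqref{bounds} and \eqref{box}, for large $k$,
\begin{equation}\label{G}
|\nabla S_k|\le G_k,\qquad r\int_{Q_r}G_k\le2\gamma\int_{Q_r}S_k .
\end{equation}

\noindent\textbf{Step 2. Most slices contain a long curve.} Fix such a $k$. Let $\sigma_t$ and $Z_t$ be the components of $\sigma_k$ and $Z_k$ along $\xi_i$. For $w\in(-r,r)^{n-2}$, consider the equation
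\[
\dot z=-\sigma_t(t,w,z),
\]
whose integral curves are level curves of $u_k$ and have slope at most $\eps_k$. Call $w$ \emph{good} if some solution with $z(0)\in\operatorname{supp}\chi$ remains in $O_k$ for all $t\in[-r,r]$. The set of good $w$ is open. We claim that it fills more than half of $(-r,r)^{n-2}$.

Let $w$ be not good, and let $z_0$ satisfy $\chi(z_0)\omega_k(0,w,z_0)>0$. Recall that $\sigma_k$ is $C^1$ in a neighborhood of $\overline{O_k}$. The solution starting from $z_0$ therefore reaches $\D O_k$, where $\omega_k=0$, at some time in $[-r,r]$. Let $I(z_0)\subset[-r,r]$ be the maximal interval about $0$ on which it lies in $O_k$, and let $\mathcal J=\D z/\D z_0>0$. We have $\dot{\mathcal J}=-\mathcal J\,\D_z\sigma_t$, so \eqref{cons} gives $\frac d{dt}(\omega_k\mathcal J)=\omega_kZ_t\mathcal J$ along the curve. Hence
\[
\omega_k(0,w,z_0)\le\int_{I(z_0)}\omega_k|Z_k|\,\mathcal J\,dt .
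\]
We multiply by $\chi(z_0)$, which is at most $\chi(z(t))+\eps_kr\|\chi'\|_\infty$. We then integrate in $z_0$ and change variables. Distinct integral curves are disjoint, so $S_k(0,w)\le\int_{-r}^rG_k(t,w)\,dt$. By the first inequality in \eqref{G},
\[
S_k(s,w)\le2\int_{-r}^rG_k(t,w)\,dt\qquad\text{for all }|s|<r .
\]
Suppose that such $w$ fill at least half of the cube, and let $A$ be the mean of $S_k$ on $Q_r$. By Poincar\'e's inequality and \eqref{G},
\[
\tfrac12A|Q_r|\le4r\int_{Q_r}G_k+\int_{Q_r}|S_k-A|\le C(n)\,r\int_{Q_r}G_k\le2C(n)\gamma A|Q_r| .
\]
This is impossible for small $\gamma$, and the claim is proved.

\medskip\noindent\textbf{Step 3. Conclusion.} For each large $k$, some $w$ is good for both normals. We obtain two continuous curves in the same plane $y_*+w+\Pi$,
\[
\Gamma_i(t)=y_*+w+t\xi_i+h_i(t)e_i\in O_k^i,\qquad|t|\le r,\qquad|h_i|\le2\gamma r .
\]
Since $\xi_1$ and $\xi_2$ are independent, the relation $s_1\xi_1-s_2\xi_2=h_2(t_2)e_2-h_1(t_1)e_1$ defines a continuous map $(t_1,t_2)\mapsto(s_1,s_2)$. For small $\gamma$ it sends $[-r,r]^2$ into itself. By Brouwer's theorem it has a fixed point, so the curves meet at some point $y$.

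The dilation factor $R_k$ is the same for both normals. Therefore $\nabla u(R_ky)$ is nonzero and makes an angle at most $\eps_k$ with both $e_1$ and $e_2$. This is absurd for large $k$, and Proposition \ref{unique} is proved.\qed

\section{Planar symmetry in the whole space}\label{s:planar}

\subsection{Separation by a planar solution -- proof of Theorem \ref{sep}}
We first carry out Step 3 of Section \ref{s:prel}.

\begin{lemma}\label{contact}
Let $u$, $U$ be solutions in $\R^n$ and $K=\{y:u(\cdot+y)\le U\}$. Suppose that $y_0\in\D K$ and $\overline B_\ell(y_0-\ell e)\subset K$, for some $\ell>0$ and some unit vector $e$. Then $e$ is a limit normal of $u$.
\end{lemma}

\begin{proof}
After translating $U$, we may assume that $y_0=0$. Then $u\le U$ and $b:=U-u(\cdot-\ell e)\ge0$. If $b\equiv0$, then $u(\cdot+y)\le u(\cdot-\ell e)$ for all $y$ near $-\ell e$. In that case $u$ is constant and $K=\R^n$, contrary to $0\in\D K$. So $b>0$, and we set
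\[
\tau=\frac{U-u}{b}\ge0 .
\]
Fix $x_0$ and write $\beta=b(x_0)$, $\tau_0=\tau(x_0)$. The estimates of Steps 1 and 2 hold on any ball about $x_0$ of fixed radius. Their constants depend on this radius, on $n$, $\ell$, and on the Lipschitz constant of $f$ on the range of $u$ and $U$, but not on $x_0$.

\medskip\noindent\textbf{Step 1. Bounds relative to $\beta$.} By Harnack's inequality and the gradient estimate,
\begin{equation}\label{har}
b\le C\beta,\qquad U-u+|\nabla(U-u)|\le C\tau_0\beta .
\end{equation}
For $|y|\le\ell$ we have $y-\ell e\in K$, so $u(x+y)\le U(x+\ell e)=u(x)+b(x+\ell e)$. Hence $|u-u(x_0)|\le C\beta$, and $-\Delta u=f(u(x_0))+O(\beta)$. Integrating against a fixed bump function shows that $f(u(x_0))=O(\beta)$. Interior estimates, first for $u$ and then for the linearized equation, give
\begin{equation}\label{C2}
|\nabla u|+|D^2u|\le C\beta .
\end{equation}
Since $0\in\D K$, there are $y_j\to0$ and $x_j$ such that $U(x_j)<u(x_j+y_j)$. By \eqref{C2}, $\tau(x_j)\le C|y_j|$. Thus $\inf\tau=0$.

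\medskip\noindent\textbf{Step 2. The direction of $\nabla u$ when $\tau_0$ is small.} For $y\in\overline B_\ell(-\ell e)$, we have $u(x+y)\le U(x)\le u(x)+C\tau_0\beta$. By \eqref{C2},
\[
\nabla u(x)\cdot y\le C\beta\big(\tau_0+|y|^2\big).
\]
For $0<s\le\ell$, this applies to $y=-se$, and to $y=s\xi-s^2e/\ell$ where $\xi\perp e$ is a unit vector. Take $s=\sqrt{\tau_0}$, or let $s\to0$ if $\tau_0=0$. With $\psi=\D_eu$, we get
\begin{equation}\label{tilt}
|\nabla u-\psi e|\le C\beta\sqrt{\tau_0},\qquad\psi\ge-C\beta\sqrt{\tau_0}.
\end{equation}
On the other hand $u(x_0)-u(x_0-\ell e)=(1-\tau_0)\beta$, so $\psi\ge\beta/(2\ell)$ at some point of $\overline B_\ell(x_0)$. The nonnegative function $\psi+C\beta\sqrt{\tau_0}$ solves the linearized equation up to a source of size $O(\beta\sqrt{\tau_0})$. Harnack's inequality and \eqref{har} now give, for small $\tau_0$,
\begin{equation}\label{pos}
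c\beta\le\psi\le C\beta,\qquad c\beta\le\D_eU\le C\beta\qquad\text{in }B_2(x_0).
\end{equation}

\noindent\textbf{Step 3. The distance between level sets.} Let $\G=\{\tau<\tau_1\}$, with $\tau_1>0$ small. By \eqref{pos}, for $x\in\G$ there is a unique $d(x)\in(-1,1)$ such that
\[
u(x)=U\big(x-d(x)e\big),
\]
and $c\tau\le d\le C\tau$. By the implicit function theorem, $d\in C^2(\G)$. Write $z=e\cdot x$, let a bar denote evaluation at $x-d(x)e$, and set $\Psi=\overline{\D_zU}$. Then $\nabla u=\overline{\nabla U}-\Psi\nabla d$. In particular $\psi=\Psi(1-\D_zd)$, and $|\nabla d|\le C\tau$ by \eqref{har}, \eqref{C2} and \eqref{pos}.

Differentiating once more and using $\Delta u=-f(u)=\overline{\Delta U}$, we obtain
\[
\Psi\Delta d+2\,\overline{\nabla\D_zU}\cdot\nabla d-\overline{\D_z^2U}\,|\nabla d|^2=0 .
\]
Define
\[
F=\Psi^2\Big[(1-\D_zd)\nabla d+\tfrac12|\nabla d|^2e\Big].
\]
Since $\nabla\Psi=\overline{\nabla\D_zU}-\overline{\D_z^2U}\,\nabla d$, we compute
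\[
\dv F=(1-\D_zd)\,\Psi\Big[\Psi\Delta d+2\nabla\Psi\cdot\nabla d+\overline{\D_z^2U}\,|\nabla d|^2\Big]=0 .
\]
Moreover $|F-\psi^2\nabla d|\le C\tau_1\psi^2|\nabla d|$. By \eqref{tilt} and \eqref{pos}, $|\nabla u-\psi e|\le C\sqrt{\tau_1}\,\psi$ in $\G$.

Finally, let $s=c\tau_1/2$. The set $\{x\in\G:d<s\}$ is nonempty because $\inf\tau=0$, and its closure lies in $\{\tau\le\tau_1/2\}\subset\G$. Given $\eps$, the set $\G$, the function $d/s$ and the field $F/s$ satisfy Definition \ref{ln} when $\tau_1$ is small enough.
\end{proof}

We can now prove Theorem \ref{sep}. The solution $v$ of \eqref{flow} starting from $u_h$ stays between $u$ and $U$. Let $P=U_h\le U$ be its limit, given by Lemma \ref{minimal}. The set $K=\{y:u(\cdot+y)\le P\}$ is closed and contains $\overline B_h$. We claim that, for some unit vector $e$,
\begin{equation}\label{slab}
\{y:|e\cdot y|\le h\}\subset K .
\end{equation}
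This is clear if $K=\R^n$. Otherwise, consider the Lipschitz function $\delta_K=\operatorname{dist}(\cdot,\R^n\setminus K)$. Let $y$ be a point of differentiability with $\ell=\delta_K(y)>0$. Then $\overline B_\ell(y)$ is contained in $K$ and touches $\D K$ at some $y_0$, and $-\nabla\delta_K(y)=(y_0-y)/\ell$. This vector is a limit normal of $u$, by Lemma \ref{contact}. On $\{\delta_K=0\}$ the gradient vanishes almost everywhere. By Proposition \ref{unique}, $\nabla\delta_K$ is almost everywhere parallel to a fixed vector $e$. So $\delta_K$ depends only on $e\cdot y$. As $\delta_K(0)\ge h$, this proves \eqref{slab}.

The function $w_0(x)=\sup\{u(x+y):|e\cdot y|\le h\}$ is bounded, Lipschitz, and depends only on $e\cdot x$. By \eqref{slab}, $u_h\le w_0\le P$. The solution of \eqref{flow} starting from $w_0$ depends only on $(t,e\cdot x)$. It lies between $v$ and $P$, hence converges to $P$. Thus $P$ is planar, and it is monotone planar by Lemmas \ref{minimal} and \ref{oned}.\qed

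\subsection{Non-existence of non-planar patterns -- proof of Theorem \ref{main} and Corollary \ref{ac}}
Let $u$ be dynamically stable and $\eps>0$. Choose $\delta>0$ such that the solution of \eqref{flow} starting from $u+\delta$ stays below $u+\eps$, and $h>0$ such that $u_h\le u+\delta$. By comparison and Lemma \ref{minimal}, there is a solution $U_h$ with $u_h\le U_h\le u+\eps$.

Theorem \ref{sep} provides a solution $P_\eps$, which is a nondecreasing function of $e_\eps\cdot x$ for some unit vector $e_\eps$, such that $u\le P_\eps\le u+\eps$. Let $\eps\to0$ along a sequence for which $e_\eps\to e$. We obtain $u(x)\le u(y)$ whenever $e\cdot x<e\cdot y$. By continuity, $u$ is a nondecreasing function of $e\cdot x$. This proves Theorem \ref{main}.

\medskip
For Corollary \ref{ac} we use the following result of Lee \cite{Le}: in every dimension, a bounded non-constant entire solution of the Allen--Cahn equation whose zero set lies in a half-space is a planar heteroclinic.

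Recall that $|u|\le1$, and choose $h$ with $u_h\le u+\delta$. By Theorem \ref{sep} with $U\equiv1$, the solution starting from $u_h$ converges locally uniformly to a monotone planar solution $P\ge u$. Such a $P$ is one of the constants $0,\pm1$, or a planar heteroclinic. If $P\not\equiv1$, the zero set of $u$ lies in a half-space; when $P\equiv0$ it is empty, by the strong maximum principle. Then $u$ would be planar. Hence $P\equiv1$.

The solution starting from $u+\delta$ lies above the one starting from $u_h$. It lies below the spatially constant solution starting from $1+\delta$, which also tends to $1$. The corollary follows.\qed

\subsection{Bounded quotients -- proof of Theorem \ref{lin}}
Assume that $u$ is not constant. The map $X=\nabla u/\varphi$ is bounded and $C^1$, and its components solve \eqref{quot}. Let $A$ be the closure of its range.

Let $x_*\in\R^n$, and let $\xi$ be a point of $A$ farthest from $x_*$. We claim that if $\xi\ne0$, then $\xi/|\xi|$ is a limit normal of $u$. Set
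\[
d=(\xi-X)\cdot(\xi-x_*),\qquad F=|\xi|^2\varphi^2\nabla d .
\]
Then $\dv F=0$ and $\inf d\le0$. The inequality $|X-x_*|\le|\xi-x_*|$ reads $d\ge\frac12|X-\xi|^2$. On $\G=\{d<2s\}$ we therefore have $|\nabla u-\varphi\xi|\le2\sqrt s\,\varphi$, and $\psi=\varphi\,(|\xi|+O(\sqrt s))$. For small $s$, the set $\G$, the function $d/s$ and the field $F/s$ satisfy Definition \ref{ln}. This proves the claim.

Taking $x_*=0$ gives a limit normal $e$. Suppose that $\theta\cdot X(x_0)>0$ for some $x_0$ and some unit vector $\theta\perp e$. Take $x_*=-t\theta$ with $t>0$. The corresponding farthest point satisfies
\[
|\xi|^2+2t\,\theta\cdot\xi\ge2t\,\theta\cdot X(x_0).
\]
Since $A$ is bounded, $\theta\cdot\xi>0$ when $t$ is large. Then $\xi/|\xi|$ is a limit normal different from $\pm e$, which contradicts Proposition \ref{unique}. Hence $\nabla u$ is everywhere parallel to $e$. The existence of $\varphi>0$ implies $\lambda_1(u)\ge0$, and Lemma \ref{oned} concludes the proof.\qed

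\begin{thebibliography}{99}
\bibitem{AC} L. Ambrosio and X. Cabr\'e. Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi. \emph{J. Amer. Math. Soc.} 13, 2000.
\bibitem{AnC} B. Andrews and J. Clutterbuck. Time-interior gradient estimates for quasilinear parabolic equations. \emph{Indiana Univ. Math. J.} 58, 2009.
\bibitem{AG} D. H. Armitage and S. J. Gardiner. \emph{Classical Potential Theory}. Springer, 2001.
\bibitem{Ba} M. T. Barlow. On the Liouville property for divergence form operators. \emph{Canad. J. Math.} 50, 1998.
\bibitem{BBG} M. T. Barlow, R. F. Bass and C. Gui. The Liouville property and a conjecture of De Giorgi. \emph{Comm. Pure Appl. Math.} 53, 2000.
\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg. Further qualitative properties for elliptic equations in unbounded domains. \emph{Ann. Scuola Norm. Sup. Pisa} 25, 1997.
\bibitem{BHM} H. Berestycki, F. Hamel and R. Monneau. One-dimensional symmetry of bounded entire solutions of some elliptic equations. \emph{Duke Math. J.} 103, 2000.
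\bibitem{CH} R. G. Casten and C. J. Holland. Instability results for reaction diffusion equations with Neumann boundary conditions. \emph{J. Differential Equations} 27, 1978.
\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra. Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional. arXiv:2609.30194.
\bibitem{Da} E. N. Dancer. Finite Morse index and linearized stable solutions on bounded and unbounded domains. \emph{Proceedings of the International Congress of Mathematicians}, 2010.
\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei. On De Giorgi's conjecture in dimension $N\ge9$. \emph{Ann. of Math.} 174, 2011.
\bibitem{Fa} A. Farina. Symmetry for solutions of semilinear elliptic equations in $\R^N$ and related conjectures. \emph{Ricerche Mat.} 48, 1999.
\bibitem{FM} P. C. Fife and J. B. McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. \emph{Arch. Ration. Mech. Anal.} 65, 1977.
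\bibitem{GG} N. Ghoussoub and C. Gui. On a conjecture of De Giorgi and some related problems. \emph{Math. Ann.} 311, 1998.
\bibitem{HMR} F. Hamel, R. Monneau and J.-M. Roquejoffre. Existence and qualitative properties of multidimensional conical bistable fronts. \emph{Discrete Contin. Dyn. Syst.} 13, 2005.
\bibitem{HM} D. Hoffman and W. H. Meeks. The strong halfspace theorem for minimal surfaces. \emph{Invent. Math.} 101, 1990.
\bibitem{Le} S. Lee. A half-space theorem for the Allen--Cahn equation in all dimensions. arXiv:2610.15014.
\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu. Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$. arXiv:2609.21680.
\bibitem{LWW} Y. Liu, K. Wang and J. Wei. Global minimizers of the Allen--Cahn equation in dimension $n\ge8$. \emph{J. Math. Pures Appl.} 108, 2017.
\bibitem{Ma} H. Matano. Asymptotic behavior and stability of solutions of semilinear diffusion equations. \emph{Publ. Res. Inst. Math. Sci.} 15, 1979.
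\bibitem{No} S. Nordmann. Symmetry properties of stable solutions of semilinear elliptic equations in unbounded domains. arXiv:1810.08504.
\bibitem{OM} T. Ogiwara and H. Matano. Stability analysis in order-preserving systems in the presence of symmetry. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 129, 1999.
\bibitem{OA} OpenAI. A positive resolution of De Giorgi's conjecture in dimension eight. Preprint, github.com/openai/math, 2026.
\bibitem{PW} F. Pacard and J. Wei. Stable solutions of the Allen--Cahn equation in dimension 8 and minimal cones. \emph{J. Funct. Anal.} 264, 2013.
\bibitem{Sa} O. Savin. Regularity of flat level sets in phase transitions. \emph{Ann. of Math.} 169, 2009.
\end{thebibliography}
\end{document}
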